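\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\js}[2]{\Big(\frac{#1}{#2}\Big)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rad}{rad}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{On sums of three primes of the form $a^2+b^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
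\subjclass[2020]{11P32 primary, 11N32, 11N36 secondary}

\begin{abstract}
We show that all but $O(X^{2/\log\log X})$ of the integers $N\le X$ with $N\equiv 3 \pmod 4$ are sums of three primes of the form $a^2+b^4$. The main new ingredient is a third moment estimate for exponential sums over $a^2+b^4$ with arbitrary bounded coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Vinogradov's theorem, that every large odd integer is a sum of three primes, is expected to hold for many thin sets of primes, subject to congruence conditions. Ter\"av\"ainen \cite{ter} proved this for the primes $a^2+b^2+1$, and Grimmelt \cite{gri} for the primes $a^2+\ell^2$, $\ell$ prime, of Fouvry and Iwaniec \cite{fou}. These sets are thinner than the primes by a power of the logarithm. Sets which are thinner by a small power of $X$ have been treated by Balog and Friedlander \cite{bf} (Piatetski-Shapiro primes) and by Leng and Sawhney \cite{ls} (primes missing a digit in a large base).

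Friedlander and Iwaniec \cite{FI} showed that there are $\asymp X^{3/4}/\log X$ primes $a^2+b^4\le X$. Apart from $2$ they are all $\equiv1\,(4)$, and the ternary Goldbach problem for these primes asks whether every large $N\equiv 3\,(4)$ is a sum of three of them. We know of no published result on this problem, even for almost all $N$. We prove that the answer is positive outside an exceptional set which is smaller than any power of $X$.

\begin{theorem}\label{main}
The number of positive integers $N\le X$ with $N\equiv3\,(4)$ which are not a sum of three primes of the form $a^2+b^4$ is $O(X^{2/\log\log X})$.
\end{theorem}

\begin{cor}\label{four}
Every large $N\equiv0\,(4)$ is a sum of four primes of the form $a^2+b^4$, one of which is at most $N^{3/\log\log N}$.
\end{cor}
\begin{proof}[Deduction of Corollary \ref{four} from Theorem \ref{main}]
By \cite{FI}, the odd primes $p=a^2+b^4\le N^{3/\log\log N}$ outnumber the exceptional integers up to $N$. Hence some $N-p$ is not exceptional.
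\end{proof}

The main obstacle is the lack of a restriction estimate with exponent below $3$ for the set $\{a^2+b^4\}$. The Tomas--Stein argument reaches only exponents above $10/3$, even if one assumes square-root cancellation on the minor arcs. We use the following substitute.

\begin{theorem}\label{moment}
Let $|\phi(a,b)|\le1$ and let $\Z\subseteq[1,X]$ be a set of $Z$ integers, $1\le Z\le X^{1/4}$. Put
\[
F(\theta):=\EE_{a\le X^{1/2}}\EE_{b\le X^{1/4}}\,\phi(a,b)e(\theta(a^2+b^4)),\qquad K(\theta):=\EE_{k\in\Z}\,e(\theta k),
\]
and $\LL:=\max_{n\le X}\tau(n)$. Then for $0<\delta_0\le1$
\[
X\int_{|F(\theta)|\le\delta_0}|F(\theta)|^3|K(\theta)|\,d\theta\ll \LL(\log X)^2\big(\delta_0^{1/4}+Z^{-1/2}\big).
\]
\end{theorem}

\begin{remark}
We do not prove that the exceptional set in Theorem \ref{main} is finite. Theorem \ref{moment} is applied with $\Z$ a set of exceptions, and it gives a saving only once $Z$ is somewhat larger than $\LL^2$. The implied constant in Theorem \ref{main} is ineffective.
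\end{remark}

\subsection{Overview of the proof}
We use Green's transference principle \cite{green} in the form of Matom\"aki, Maynard and Shao \cite{mms}. As in \cite{gri}, this needs a pseudorandom majorant which overcounts our primes by a factor less than $3$. We take the linear sieve of level $X^{0.68}$ on the sequence $a^2+b^4$.

On the minor arcs, moduli $d\le X^{0.49}$ are handled by summing over $a$. Every larger modulus in the support of the sieve has a factor in $[X^{0.26},X^{0.396}]$, which gives a Type II sum. There we factorize in $\ZZ[i]$ and apply Cauchy--Schwarz, following \cite{fou,FI}. As in Merikoski \cite{mer}, we keep the long variable primitive, which forces a certain greatest common divisor to divide a determinant. We then sum along the shortest vector of a lattice, as in \cite{gri}. Here this leads to quartic Weyl sums, and we count the lattices for which such a sum can be large.

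We also need the primes $a^2+b^4$ in residue classes to any fixed modulus. Milovic \cite{mil} proved an asymptotic formula with $a$ fixed modulo $16$ and $b$ modulo $4$. In Section \ref{apsection} we derive the case we need from the asymptotic sieve and the character sum estimates of \cite{FI}, following the plan of that paper.

Finally, Theorem \ref{moment} controls the small Fourier coefficients. Its proof combines two inequalities. The first is a Hilbert--Schmidt bound, in the spirit of the Strichartz estimates for orthonormal systems \cite{fs,nak}. The second gains from an exponential sum over the exceptional set, a device familiar from the work of Wooley \cite{woo}.

We prove Theorem \ref{moment} in Section \ref{momentsection}. Sections \ref{typeisection} and \ref{typeiisection} contain the Type I and Type II estimates, Section \ref{majsection} constructs the majorant, and Section \ref{finalsection} completes the proof.

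\subsection{Notations and conventions}
\begin{itemize}
\item $\eps$ is arbitrarily small. The letters $\eta,\eta'$ denote small positive constants and $C$ a large one; they may change from line to line.
\item $n\sim N$ means $N<n\le2N$, and $\EE$ denotes an average.
\item $\M(Q,X):=\{\alpha:\|q\alpha\|\le Q/X\text{ for some }1\le q\le Q\}$.
\item $u,w,z$ are Gaussian integers and $w\cdot z:=\Re(\overline wz)$. We call $z=r+is$ primitive if $(r,s)=1$, and primary if $z\equiv1\,(2+2i)$.
\item $\one_\square$ is the indicator function of the positive squares.
\item Coefficients are divisor-bounded if they are $O(\tau(n)^C)$, with $n=|z|^2$ for a Gaussian variable.
\end{itemize}

\section{Lemmas}
\subsection{Elementary estimates}
We use the divisor bound and the classical large sieve freely, as well as the standard estimate
\begin{equation}\label{divmoment}
\sum_{0<a^2+b^4\le X}\tau(a^2+b^4)^k\ll_k X^{3/4}(\log X)^{O_k(1)}.
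\end{equation}
We also use two facts about a lattice $\Lambda$ in the plane. A symmetric convex body which contains two independent vectors of $\Lambda$ contains $O(\mathrm{area}/\det\Lambda)$ points of $\Lambda$. A semialgebraic set of bounded complexity in a disc of radius $R$ contains $\mathrm{area}/\det\Lambda+O(1+R/\lambda_1)$ points of $\Lambda$, where $\lambda_1$ is the length of a shortest non-zero vector.

The following form of Weyl's inequality is a consequence of \cite[Proposition 4.3]{gt}.
\begin{lemma}\label{weyl}
Let $I$ be an interval of at most $T$ integers, let $0<\delta<1/2$, and let $P(t)=\gamma t^k+\cdots$ be a real polynomial of degree at most $k\le4$. If $|\sum_{t\in I}e(P(t))|\ge\delta T$, then $\|q\gamma\|\le\delta^{-C}T^{-k}$ for some $1\le q\le\delta^{-C}$.
\end{lemma}

\begin{lemma}\label{bohr}
Let $\alpha\notin\M(Q,X)$ and $\mathcal B(R):=\{\ell\in\ZZ:0<|\ell|\le R,\ \|\alpha\ell\|\le R/X\}$. Then either $|\mathcal B(R)|\ll R^2/X$, or $\mathcal B(R)\subseteq\{jq_0:0<|j|\le R/Q\}$ for some $1\le q_0\le R$.
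\end{lemma}
\begin{proof}
Consider the points of the lattice $\{(\ell,X(\alpha\ell-k)):\ell,k\in\ZZ\}$, of determinant $X$, in $[-R,R]^2$. If two are independent, or if $\mathcal B(R)$ is empty, the first alternative holds. Otherwise they are the multiples of one vector $(q_0,y)$ with $q_0\geq1$, and $\max(q_0,|y|)>Q$ by hypothesis.
\end{proof}

\subsection{Large sieve bounds and Jacobi symbols}
The first lemma is the large sieve of Fouvry and Iwaniec \cite{fou}.
\begin{lemma}\label{roots}
For any complex numbers $\gamma_n$,
\[
\sum_{d\sim D}\sum_{\nu^2+1\equiv0\,(d)}\Big|\sum_{|n|\le N}\gamma_ne(\nu n/d)\Big|^2\ll(D+N)\sum_n|\gamma_n|^2 .
\]
\end{lemma}

The next is a weak form of \cite[Proposition 14.1]{FI}, summed over dyadic boxes.
\begin{lemma}\label{jacobi}
There is an absolute $\eta_0\in(0,1)$ such that the following holds. If $1\le D\le N$ and $\gamma_z$ is divisor-bounded and supported on $z=r+is$ with $(r,2s)=1$ and $|z|^2\sim N$, then
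\[
\sum_{\substack{d\sim D\\ d\ \mathrm{odd}}}\ \sum_{a\,(d)}\Big|\sum_{s\equiv ar\,(d)}\gamma_z\js rd\Big|^2\ll N^2(\log N)^C\min(D,N/D)^{-\eta_0}.
\]
\end{lemma}

The third is contained in \cite[Propositions 23.1 and 23.2]{FI}.
\begin{lemma}\label{spin}
Let $\psi(z)=\chi(z)(z/|z|)^k$, with $\chi$ a character of $\ZZ[i]$ modulo $4q$, and put
\[
\lambda(n):=\sum_{\substack{z=r+is\ \mathrm{primary}\\|z|^2=n}}\psi(z)\,i^{(r-1)/2}\js s{|r|}.
\]
Then $\sum_{n\le N}\lambda(mn)\ll(mq(1+|k|))^CN^{3/4+\eps}$, and for bounded $\xi_m,\zeta_n$
\[
\sum_{m\le M}\sum_{n\le N}\xi_m\zeta_n\lambda(mn)\ll(M+N)^{1/12}(MN)^{11/12+\eps}.
\]
\end{lemma}

\subsection{The asymptotic sieve}
We quote \cite[Proposition 2.1]{FI}, proved in \cite{asp}, with the parameters there chosen as $D=x^{0.69}$, $\Delta=x^{0.01}$, $\delta=x^\eta$ and $P=2$. Put
\[
\beta(n,J):=\mu(n)\sum_{c\mid n,\ c\le J}\mu(c).
\]
\begin{lemma}\label{asp}
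Let $a_n\ge0$ be supported on odd $n$, let $S_d(x):=\sum_{n\le x,\,d\mid n}a_n$ and $S:=S_1$, and let $g$ be multiplicative. Suppose that
\begin{gather*}
S(x)\gg S(\sqrt x)(\log x)^2+x^{1/3}\Big(\sum_{n\le x}a_n^2\Big)^{1/2},\qquad S_d(x)\ll\frac{\tau(d)^8}dS(x)\quad(d\le x^{1/3}),\\
0\le g(p^2)\le g(p)<1,\qquad g(p)\ll p^{-1},\qquad g(p^2)\ll p^{-2},\\
\sum_{p\le y}g(p)=\log\log y+c+O((\log y)^{-10}).
\end{gather*}
Let $0<\eta<0.01$. Suppose that for every $A>0$, uniformly in $y\le x$, $1\le J\le x^{0.31}$ and $x^{0.335}<N<x^{1/2-\eta}$, both
\[
\sum_{\substack{d\le x^{0.7}\\ d\ \mathrm{cubefree}}}|S_d(y)-g(d)S(y)|\quad\text{and}\quad\sum_m\Big|\sum_{\substack{n\sim N,\ mn\le x\\(m,n)=1}}\beta(n,J)a_{mn}\Big|
\]
are $\ll_A S(x)(\log x)^{-A}$. Then for large $x$, with an implied constant independent of $\eta$,
\[
\sum_{p\le x}a_p\log p=(1+O(\eta))S(x)\prod_p(1-g(p))(1-1/p)^{-1}.
\]
\end{lemma}

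\subsection{Dense functions}
The following is the case of bounded functions in \cite[Proposition 3.1]{mms}.
\begin{lemma}\label{dense}
There are absolute constants $\eta_1,c_1>0$ with the following property. If $g_1,g_2,g_3:\{1,\dots,L\}\to[0,1]$ have mean at least $0.335$ on every arithmetic progression of length at least $\eta_1L$, then $g_1*g_2*g_3(m)\ge c_1L^2$ for all $m\in[L/2,L]$.
\end{lemma}

\section{Proof of Theorem \ref{moment}}\label{momentsection}
In this section $A:=\lfloor X^{1/2}\rfloor$ and $B:=\lfloor X^{1/4}\rfloor$. A non-zero integer has at most $\LL$ representations as $a^2-a'^2$, and at most $\LL$ as $b^4-b'^4$. Let $\rho(h):=\int_0^1|F(\theta)|^2e(h\theta)\,d\theta$. Counting the solutions of $a^2+b^4+h=a'^2+b'^4$ separately for $a\ne a'$ and $a=a'$, we get
\begin{equation}\label{rho}
X|\rho(h)|\le X(AB)^{-2}(\LL B^2+\LL A+AB\one_{h=0})\ll\LL+X^{1/4}\one_{h=0}.
\end{equation}
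Similarly, for $k,k'\in\Z$,
\begin{equation}\label{coll}
\EE_{b,b',k,k'}\one_{b^4+k=b'^4+k'}\le\frac1{BZ}+\frac{\LL}{B^2}\ll\frac{\LL}{X^{1/4}Z}.
\end{equation}

\begin{lemma}\label{largevalues}
Let $\theta_1,\dots,\theta_R$ be $1/X$-separated modulo $1$, with $|F(\theta_r)|\ge\delta\ge2A^{-1/2}$ and $|K(\theta_r)|\ge\zeta>0$. Then
\[
\delta^3\zeta R\ll\LL\big((\delta/\zeta)^{1/3}+Z^{-1/2}\big).
\]
\end{lemma}
\begin{proof}
Put $E(n):=\sum_re(n\theta_r)$, $\Psi(\theta):=\EE_be(\theta b^4)$ and
\[
\Sigma^2:=\sum_{r,s}|\Psi(\theta_r-\theta_s)|^2=\EE_{b,b'}|E(b^4-b'^4)|^2 .
\]
We bound $\Sigma$ from below and from above.

Choose $|\xi_r|=1$ with $\xi_rF(\theta_r)\ge\delta$. Define vectors $x_a:=(e(-\theta_ra^2))_r$ and $y_b:=(\xi_re(\theta_rb^4))_r$, and matrices $G:=\EE_ax_ax_a^*$ and $H:=\EE_by_by_b^*$. Then $\tr H=R$, and $H$ has Hilbert--Schmidt norm $\Sigma$. By Cauchy--Schwarz
\[
\delta^2R^2\le\EE_{a,b}|x_a^*y_b|^2=\tr(GH).
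\]
The non-zero eigenvalues of $G$ are those of the $A\times A$ matrix with entries $A^{-1}E(a^2-a'^2)$. Its diagonal entries equal $R/A$. By the large sieve, the squared moduli of its other entries have sum at most
\[
A^{-2}\LL\sum_{|n|\le X}|E(n)|^2\ll\LL R .
\]
Hence the eigenvalues $\lambda_j$ of $G$ satisfy $\sum_j\max(\lambda_j-R/A,0)^2\ll\LL R$. Computing the trace in an eigenbasis of $G$ gives
$\tr(GH)\le R^2/A+O((\LL R)^{1/2}\Sigma)$. Since $\delta^2\ge4/A$, we conclude that
\begin{equation}\label{lower}
\delta^4R^3\ll\LL\Sigma^2 .
\end{equation}

Next apply the large sieve to $F(\theta)K(\theta)\Psi(\theta-\theta_s)$ and sum over $s$. This gives
\begin{align*}
\delta^2\zeta^2\Sigma^2&\ll X\int_0^1|F(\theta)K(\theta)|^2\sum_s|\Psi(\theta-\theta_s)|^2d\theta\\
&=X\,\EE_{b,b',k,k'}\overline{E(b^4-b'^4)}\rho(b^4-b'^4+k-k')\ll\LL(\Sigma+R/Z),
\end{align*}
by \eqref{rho}, \eqref{coll} and Cauchy--Schwarz. Therefore
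\[
\Sigma^2\ll\LL^2(\delta\zeta)^{-4}+\LL RZ^{-1}(\delta\zeta)^{-2}.
\]
By \eqref{lower}, either $R^3\ll\LL^3\delta^{-8}\zeta^{-4}$ or $R^2\ll\LL^2\delta^{-6}\zeta^{-2}Z^{-1}$, as required.
\end{proof}

We now prove the theorem. By \eqref{rho} we have $X\int|F|^2\ll X^{1/4}$ and $X\int|FK|^2\ll\LL X^{1/4}/Z$. So by Cauchy--Schwarz the set where $|F|\le2A^{-1/2}$ contributes $O(\LL^{1/2}Z^{-1/2})$. The set where $|K|\le1/X$ contributes $O(X^{-3/4})$.

Split the remaining range into $O((\log X)^2)$ sets on which $|F|\sim\delta$ and $|K|\sim\zeta$, with $2A^{-1/2}\le\delta\le\delta_0$. If a maximal $1/X$-separated subset of such a set has $R$ points, then the set contributes $O(\delta^3\zeta R)$. Lemma \ref{largevalues} for a one-point set $\Z$ also gives $R\ll\LL\delta^{-3}$. Thus
\[
\delta^3\zeta R\ll\LL\min\big(\zeta,(\delta/\zeta)^{1/3}+Z^{-1/2}\big)\le\LL(\delta^{1/4}+Z^{-1/2}),
\]
and the theorem follows. \qed

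\section{Set-up and Type I information}\label{typeisection}
For odd $n$ let $r(n)$ be the number of representations $n=a^2+b^4$ with coprime $a,b\ge1$, and put $r(n)=0$ for even $n$.

To describe the local densities, let $(a,b)$ be Haar-random in $\prod_p\ZZ_p^2$, conditioned on $a\not\equiv b\,(2)$ and on no prime dividing both $a$ and $b$. This event has probability $4/\pi^2$. Put
\[
\n:=a^2+b^4,\qquad\varrho(d):=\PP(d\mid\n),\qquad c_0:=\frac4{\pi^2}\int_0^1\sqrt{1-t^4}\,dt .
\]
The $p$-adic components of $\n$ are independent. We have $\varrho(2)=0$ and $\varrho(p^k)=(1+\chi_4(p))/(p^{k-1}(p+1))$ for odd $p$. Hensel's lemma gives the following.
\begin{enumerate}
\item[(H)] Given its residue modulo $p$ (modulo $16$ if $p=2$), the $p$-adic component of $\n$ is uniformly distributed in that residue class.
\end{enumerate}

\begin{prop}\label{typei}
There are absolute $\eta,C>0$ such that for $x\le X$ and any function $|\phi|\le1$ of period $q$,
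\[
\sum_{\substack{d\le X^{0.7}\\ d\ \mathrm{cubefree}}}\Big|\sum_{n\le x,\ d\mid n}r(n)\phi(n)-c_0x^{3/4}\,\EE[\phi(\n)\one_{d\mid\n}]\Big|\ll q^CX^{3/4-\eta}.
\]
\end{prop}
\begin{proof}
For coprime $a,b$ we have $d\mid a^2+b^4$ if and only if $a\equiv\nu b^2\,(d)$ for some root $\nu$ of $\nu^2+1\equiv0\,(d)$, and this root is unique. Detect coprimality by $\sum_{e\mid(a,b)}\mu(e)$, both in the sum and in the expectation. By the divisor bound, the terms $e>X^{\eta'}$ contribute $O(X^{3/4-\eta'+\eps})$.

For smaller $e$ put $k:=(2eq)^2$, and fix $(d,k)$, the root modulo $(d,k)$, and $(a,b)\equiv(a_0,b_0)\,(k)$. Note that $d/(d,k)$ is coprime to $k$. Let $\Omega$ be the region $a,b>0$, $a^2+b^4\le x$. It suffices to show for $D\le X^{0.7}$ that
\begin{equation}\label{rect}
\sum_{\substack{d\sim D\\(d,k)=1}}\sum_\nu\Big|\sum_{\substack{(a,b)\in\Omega,\ a\equiv\nu b^2\,(d)\\(a,b)\equiv(a_0,b_0)\,(k)}}1-\frac{\mathrm{area}(\Omega)}{dk^2}\Big|\ll k^CX^{3/4-1/120+\eps}.
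\end{equation}

Let $Y:=X^{1/120}$ and split the range of $b$ into $O(Y)$ intervals of length $X^{1/4}/Y$. On each, replace $\one_\Omega$ by a smooth function $f(a)$ supported on $|a|\le2X^{1/2}$, with $f^{(j)}\ll_j(Y/X^{1/2})^j$. This can be done by changing the weights of $O(X^{3/4}/Y)$ points, which costs $O(X^{3/4+\eps}/Y)$. By Poisson summation the sum over $a$ equals
\[
\sum_he\Big(\frac{\nu hb^2\overline k}{d}+\frac{ha_0\overline d}k\Big)\int f(dky)e(-hy)\,dy .
\]
The term $h=0$ gives the main term with an admissible error, and the terms $|h|>H:=kDYX^{-1/2+\eps}$ are negligible.

For the other terms fix $y\ll X^{1/2}/D$ and the class of $h$ modulo $k$. Then $hb^2=kn+n_0$ with $n_0$ fixed. Up to a factor of modulus one, the sum over $h$ and $b$ is $\sum_n\gamma_ne(\nu n/d)$, where $|n|\ll HX^{1/2}$ and $\sum|\gamma_n|^2\ll HX^{1/4+\eps}$. By Cauchy--Schwarz and Lemma \ref{roots}, the total is
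\[
\ll k^CX^\eps Y\,\frac{X^{1/2}}D\,D^{1/2}(YD)^{1/2}(YDX^{-1/4})^{1/2}=k^CY^2D^{1/2}X^{3/8+\eps}.
\]
This proves \eqref{rect}.
\end{proof}

\begin{prop}\label{typeiminor}
For every $\eta>0$ there is $\eta'>0$ such that for $\alpha\notin\M(X^\eta,X)$ and $x\le X$,
\[
\sum_{d\le X^{0.49}}\mu^2(d)\Big|\sum_{n\le x,\ d\mid n}r(n)e(\alpha n)\Big|\ll X^{3/4-\eta'}.
\]
\end{prop}
\begin{proof}
Let $Y$ be a small power of $X$. Fix $d$ and $b$; we may assume that $(d,2b)=1$. The conditions on $a$ are a signed combination of $O(X^\eps)$ congruences to moduli $de$ with $e\mid 2b$. Suppose that one of the resulting sums of $e(\alpha a^2)$ exceeds $X^{1/2}/(dY)$ in absolute value. Then $e\ll Y$, and Lemma \ref{weyl} gives
\begin{equation}\label{badd}
\|q\alpha d^2\|\le Y^Cd^2/X\quad\text{for some }1\le q\le Y^C.
\end{equation}
The other $d$ contribute $O(X^{3/4+\eps}/Y)$.

Suppose that $T$ values $d\sim D$ satisfy \eqref{badd} with a given $q$. The numbers $q(d_1^2+d_2^2)$ formed from them lie in $\mathcal B(8Y^CD^2)$, and each occurs $O(X^\eps)$ times. Lemma \ref{bohr} gives $T^2\ll X^\eps Y^{2C}D^2(X^{-0.02}+X^{-\eta})$. Each such $d$ contributes $O(X^{3/4+\eps}/D)$, so the result follows if $Y$ is a small enough power of $X$.
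\end{proof}

\section{Type II information}\label{typeiisection}
Let $X^{0.26}\le N\le X^{1/2-\eta}$ and $M:=X/N$. In this section $w,z_1,z_2$ are primitive and $|z_j|^2\sim N$. Put $\Delta:=\Im(\overline{z_1}z_2)$, $h:=|z_1|^2-|z_2|^2$ and
\[
V_\alpha(z_1,z_2):=\sum_{|w|^2\le M}\one_\square(w\cdot z_1)\one_\square(w\cdot z_2)e(\alpha h|w|^2).
\]
We let $Y$ be a power of $X$ whose exponent is sufficiently small in terms of $\eta$.

\subsection{Decomposition into lattices}
If $\Delta=0$ then $z_2=\pm z_1$, and these pairs contribute $O(X^{3/4+\eps})$ to $\sum|V_\alpha|$. Each $\Delta\ne0$ arises from $O(1)$ values of $z_2$ for a given $z_1$, and so from $O(N)$ pairs.

Let $\Delta\ne0$. Complete $z_1$ to a basis $z_1,z'$ of $\ZZ^2$ with determinant $1$. Then $z_2=\kappa z_1+\Delta z'$ with $(\kappa,\Delta)=1$. The pairs $(y_1,y_2)$ of dot products of a Gaussian integer with $z_1,z_2$ are exactly the solutions of $y_2\equiv\kappa y_1\,(\Delta)$. For $y_j=w\cdot z_j$ we have
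\[
i\Delta w=y_1z_2-y_2z_1 .
\]
Since $w$ is primitive, $(y_1,y_2)\mid\Delta$. Thus $y_j=g^2c_j^2$ with $g^2\mid\Delta$ and coprime $c_1,c_2>0$, and $\cc=(c_1,c_2)$ lies in the lattice
\[
\Lambda:=\{\cc:c_2\equiv\omega c_1\ (\Delta/g^2)\}
\]
for a unique root $\omega$ of $\omega^2\equiv\kappa\ (\Delta/g^2)$. There are $O(X^\eps)$ pairs $(g,\omega)$.

Conversely, $w(\cc):=g^2(c_1^2z_2-c_2^2z_1)/(i\Delta)$ is a $\ZZ[i]$-valued quadratic form on $\Lambda$. So $V_\alpha$ is the sum over $(g,\omega)$ of sums over the $\cc\in\Lambda$ which satisfy
\begin{gather}
c_1,c_2>0,\qquad|w(\cc)|^2\le M,\label{size}\\
p\nmid\cc\quad\text{and}\quad p\nmid w(\cc)\quad\text{for every prime }p.\label{cop}
\end{gather}
For each $p$, the vectors excluded by \eqref{cop} form a union of at most three subgroups of $\Lambda/p\Lambda$. If $p\nmid\Delta$, only $p\Lambda$ is excluded.

By \eqref{size} we have $g|\cc|\ll X^{1/4}$ and
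\[
g^2\big(c_1|z_2|^{1/2}-c_2|z_1|^{1/2}\big)^2\le g^2\big|c_1^2|z_2|-c_2^2|z_1|\big|\le|\Delta|M^{1/2}.
\]
Hence $\cc$ is a primitive vector of $\Lambda$ in a rectangle of area $O(g^{-2}X^{1/2}(|\Delta|/N)^{1/2})$ centred at the origin. It follows that
\begin{equation}\label{trivial}
V_\alpha(z_1,z_2)\ll X^{1/2+\eps}(N|\Delta|)^{-1/2}.
\end{equation}

\subsection{Degenerate pairs}
Let $\vv$ be a shortest non-zero vector of $\Lambda$, so that $g^2|\vv|^2\ll|\Delta|$. Then $u:=w(\vv)$ satisfies
\begin{equation}\label{u}
0<|u|\ll N^{1/2},\qquad u\cdot z_1\text{ and }u\cdot z_2\text{ are squares, possibly }0.
\end{equation}
For any $u$ with $0<|u|\ll N^{1/2}$, let $Z(u)$ count the $z$ with $|z|^2\le 2N$ for which $u\cdot z$ is a square. Write $u=k_1k_2^2u^*$ with $u^*$ primitive and $k_1$ squarefree. Then $u^*\cdot z=k_1c^2$ for some $c\geq0$, and each $c$ gives $O(N^{1/2}/|u^*|)$ values of $z$. Hence $Z(u)\ll N^{3/4}(k_1|u^*|)^{-1/2}$. Since $\sum_{k_1k_2^2\le y}1/k_1\ll y^{1/2}$, we obtain
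\begin{equation}\label{Zu}
\sum_{|u^*|\le N^{1/2}/Y^2}Z(u)^2\ll\frac{N^2}Y,\qquad Z(u)\ll YN^{1/2}\quad\text{if }|u^*|>\frac{N^{1/2}}{Y^2}.
\end{equation}

Call $(z_1,z_2)$ \emph{degenerate} if $|\Delta|\le N/Y$, or if $|u^*|\le N^{1/2}/Y^2$ for some $(g,\omega)$. There are $O(N^2/Y)$ such pairs. By \eqref{trivial} and \eqref{Zu},
\begin{equation}\label{degenerate}
\sum_{\text{degenerate}}|V_\alpha(z_1,z_2)|\ll NX^{1/2+\eps}Y^{-1/2}.
\end{equation}
For the other pairs, the bound $|u|\ll g^2|\vv|^2N^{1/2}/|\Delta|$ shows that $T:=X^{1/4}/(g|\vv|)$ satisfies
\begin{equation}\label{T}
X^{1/4}N^{-1/2}\ll T\ll Y^{3/2}X^{1/4}N^{-1/2}.
\end{equation}

\subsection{Minor arcs}
\begin{prop}\label{typeii}
For every $\eta>0$ there is $\eta'>0$ such that the following holds. If $X^{0.26}\le N\le X^{0.396}$, $\alpha\notin\M(X^\eta,X)$, and $\xi_m,\zeta_n$ are divisor-bounded, then
\[
\sum_{m\le X/N}\sum_{n\sim N}\xi_m\zeta_n\,r(mn)e(\alpha mn)\ll X^{3/4-\eta'}.
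\]
\end{prop}
\begin{proof}
We first show that
\begin{equation}\label{disp}
\sum_{z_1,z_2}|V_\alpha(z_1,z_2)|\ll NX^{1/2+\eps}Y^{-1/2}.
\end{equation}
Fix a non-degenerate pair and $(g,\omega)$. Write $\cc=t\vv+k\vv'$ in a basis $\vv,\vv'$ of $\Lambda$. Then $k\ll X^{1/2}/(T|\Delta|)$, and $k=0$ gives at most one term.

For fixed $k\ne0$, condition \eqref{size} restricts $t$ to $O(1)$ intervals of length $O(T)$. Condition \eqref{cop} involves only primes $p\mid k\Delta$, so it is a signed combination of $O(X^\eps)$ congruences $t\equiv t_0\,(e)$. The phase is a quartic polynomial in $t$ with leading coefficient $\alpha h|u|^2$. If all the resulting sums are at most $T/Y^2$ in absolute value, for all $(g,\omega)$, then $V_\alpha\ll X^{1/2+\eps}/(NY)$, which is acceptable.

Otherwise some sum with $e\ll Y^2$ is large. By Lemma \ref{weyl} and \eqref{T}, either $h=0$ or
\begin{equation}\label{bad}
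h|u|^2\text{ divides an element of }\mathcal B(R),\qquad R:=Y^CN^2 .
\end{equation}
By \eqref{trivial} it suffices to show that this happens for $O(N^2/Y)$ pairs. Each value of $h$ occurs for $O(NX^\eps)$ pairs, which disposes of $h=0$. For \eqref{bad} we apply Lemma \ref{bohr}.

In its first alternative there are $O(X^\eps R^2/X)$ choices of $(h,u)$. By \eqref{Zu} there are then $O(YN^{1/2})$ choices of $z_1$, and these leave $O(X^\eps)$ choices of $z_2$. The number of pairs is therefore
\[
\ll Y^{2C+1}N^{9/2}X^{-1+\eps}\le Y^{2C+1}N^2X^{-0.01+\eps}.
\]
In the second alternative we may write $h=q_1h'$ and $|u|^2=q_2m'$, where $q_1,q_2$ divide $q_0$ and $|h'|m'\le RX^{-\eta}$. So either $h$ or $u$ lies in a fixed set of size $O(X^\eps(RX^{-\eta})^{1/2})$. Each $h$ gives $O(NX^\eps)$ pairs, and by \eqref{Zu} each $u$ gives $O(Y^2N)$ pairs. The number of pairs is $O(Y^{C+2}N^2X^{-\eta/2+\eps})$. Together with \eqref{degenerate} this proves \eqref{disp}.

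By Cauchy--Schwarz, \eqref{disp} gives, for any divisor-bounded coefficients supported on primitive $w,z$,
\begin{equation}\label{separated}
\sum_{|w|^2\le M}\sum_{|z|^2\sim N}\xi_w\zeta_z\one_\square(w\cdot z)e(\alpha|wz|^2)\ll X^{3/4+\eps}Y^{-1/4}.
\end{equation}
For odd $m,n$, unique factorization of $b^2\pm ia=\overline wz$ shows that $8r(mn)$ is the sum of $\one_\square(w\cdot z)$ over primitive $w,z$ with $|w|^2=m$, $|z|^2=n$ and $(w,z)=1$. Detect the last condition by M\"obius inversion over ideals $\mathfrak e\mid(w,z)$. The ideals of norm at most $Y^{1/8}$ give $O(Y^{1/8})$ sums of the form \eqref{separated}. For the others, $\overline wz=b^2\pm ia$ is divisible by a rational integer greater than $Y^{1/8}$. By the divisor bound they contribute $O(X^{3/4+\eps}Y^{-1/8})$.
\end{proof}

\subsection{An asymptotic formula for $\alpha=0$}
For $\Delta\ne0$ and $p^k\,\|\,\Delta$, $k\ge0$, put
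\[
\sigma_p:=p^k\operatorname{meas}\Big\{(b_1,b_2)\in\ZZ_p^2:\ \Big(b_1,\frac{b_2^2-\kappa b_1^2}{p^k}\Big)\in\ZZ_p^2\setminus p\ZZ_p^2\Big\},\qquad\sigma:=\prod_p\sigma_p .
\]
Then $\sigma_p$ depends only on $k$ and on $\kappa$ modulo $p^k$, and
\begin{equation}\label{sigma}
\sigma_p=\begin{cases}1-p^{-2}&\text{if }k=0,\\(1-1/p)\big(1+(\frac\kappa p)\big)&\text{if }k=1\text{ and }p>2,\\O(k+1)&\text{in all cases.}\end{cases}
\end{equation}
Let $|\Delta|\I$ be the area of the region $b_1,b_2>0$, $|b_1^2z_2-b_2^2z_1|\le|\Delta|M^{1/2}$. If $\vartheta$ is the angle between $z_1$ and $z_2$, polar coordinates for $w$ give
\[
\I=\frac{M^{1/2}j(\vartheta)}{4|z_1z_2|^{1/2}},\qquad j(\vartheta):=\int_{\vartheta-\pi/2}^{\pi/2}\frac{dt}{\sqrt{\cos t\cos(t-\vartheta)}} .
\]
This elliptic integral satisfies $j(\vartheta)\ll\log(4/\vartheta)$ and $j'(\vartheta)\ll1/\vartheta$. We set $\sigma\I:=0$ when $\Delta=0$.

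\begin{prop}\label{asymp}
For every $\eta>0$ there is $\eta'>0$ such that for $X^{0.26}\le N\le X^{1/2-\eta}$,
\[
\sum_{z_1,z_2}|V_0(z_1,z_2)-\sigma\I|\ll NX^{1/2-\eta'}.
\]
\end{prop}
\begin{proof}
Degenerate pairs are handled by \eqref{degenerate} and the bound $\sigma\I\ll X^{1/2+\eps}/N$. For the others, inclusion--exclusion at the primes $p\mid\Delta$ turns \eqref{cop} into a signed combination of $O(X^\eps)$ sublattices $\Lambda'\subseteq\Lambda$. The remaining primes give a sum of $\mu(e)$ times the number of points of $e\Lambda'$ satisfying \eqref{size}, over $e\ll T$ with $(e,\Delta)=1$.

Replacing each count by area divided by determinant costs $O(T/e)$. Completing the sum over $e$ costs $O(X^{1/2}/(T|\Delta|))=O(T)$. The decomposition according to $(g,\omega)$ is equally valid over $\prod_p\ZZ_p$, so the main terms add up to $\sigma\I$. By \eqref{T} the error $O(X^\eps T)$ is $O(X^{1/2}/(NY))$.
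\end{proof}

\section{Primes in arithmetic progressions}\label{apsection}
\begin{prop}\label{ap}
Fix $q$ and $t$ with $(t,q)=1$ and $\PP(\n\equiv t\,(q))>0$. Then
\[
\sum_{p\le X,\ p\equiv t\,(q)}r(p)\log p=(1+o(1))\,\mathfrak S_q\,\PP(\n\equiv t\,(q))\,c_0X^{3/4},
\]
where $\mathfrak S_q:=\prod_p(1-\varrho(p)\one_{p\nmid q})(1-1/p)^{-1}$.
\end{prop}

We apply Lemma \ref{asp} with $a_n=r(n)\one_{n\equiv t\,(q)}$, $g(d)=\varrho(d)\one_{(d,q)=1}$ and $\eta$ arbitrarily small. The hypothesis on $S_d(y)-g(d)S(y)$ follows from Proposition \ref{typei}, and the preliminary hypotheses are immediate. It remains to check the bilinear hypothesis.

So let $X^{0.335}<N<X^{1/2-\eta}$ and $J\le X^{0.31}\le N^{0.95}$. Put $\beta_z:=\beta(|z|^2,J)$ for primary $z=r+is$ with $|z|^2\sim N$, and $\beta_z:=0$ otherwise. This is supported on primitive $z$. A \emph{piece} is the restriction of $\beta_z$ to a polar box and a residue class of modulus $(\log X)^{O(1)}$. Below, $A$ is arbitrarily large, and $H,H_1,H_2$ are powers of $\log X$, each sufficiently large in terms of $A$ and the preceding ones.

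\subsection{The coefficients}
\begin{lemma}\label{sw}
For every piece $\beta'$, both $\sum_z\beta'_z$ and $\sum_z\beta_z'(\frac s{|r|})$ are $O(N(\log X)^{-A})$.
\end{lemma}
\begin{proof}
We may fix $z$ modulo $8$, and then expand the conditions on the residue class and on $\arg z$ into characters $\psi$ of conductor $(\log X)^{O(1)}$. We must bound $\sum\beta(n,J)\lambda(n)$ over a subinterval of $(N,2N]$. In the first case $\lambda(n)$ is the sum of $\psi(z)$ over primary $z$ of norm $n$, and in the second it is as in Lemma \ref{spin}. We have
\[
\beta(n,J)=\sum_{\substack{n=ck,\ c\le J\\(c,k)=1}}\mu^2(c)\mu(k)=\sum_{\substack{n=jk\\ \rad(j)\le J}}\mu(k).
\]
In the first case, use the first expression and apply the Siegel--Walfisz theorem for $\mathbb Q(i)$ (see \cite[Section 16]{FI}) to the sum over $k\ge N^{0.05}$.

In the second case use the second expression. There are $O(JN^\eps)$ values of $j$, so those with $j>N^{0.97}$ contribute $O(N^{0.99})$. For $N^{\eta'}<j\le N^{0.97}$ the bilinear bound of Lemma \ref{spin} saves a power of $N$. For $j\le N^{\eta'}$, with $\eta'$ small, Vaughan's identity for $\mu$ with cut-offs $N^{\eta'}$ reduces the sum to the two bounds of that lemma.
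\end{proof}

\subsection{Reduction to the main term}
For odd coprime $m,n$, the number $2r(mn)$ is the sum of $\one_\square(w\cdot z)$ over primitive $w$ and primitive primary $z$ of norms $m$ and $n$. Insert this formula and detect $(m,n)=1$ by $\sum_{e\mid(m,n)}\mu(e)$.

The terms with $e>H$ involve only pairs $(a,b)$ with $e^2\mid a^2+b^4$. The number of these with $H<e\le X^{1/3}$ is
\[
\ll\sum_{H<e\le X^{1/3}}\sum_{b\le X^{1/4}}\tau(e)\Big(\frac{X^{1/2}(e,b)}{e^2}+1\Big)\ll X^{3/4}H^{-1/2}.
\]
For $e>X^{1/3}$ there are $O(X^{7/12+\eps})$ pairs, since $a^2-le^2=-b^4$ has $O(X^\eps)$ solutions in our range for given $b$ and $l\le X^{1/3}$. By Cauchy--Schwarz and \eqref{divmoment}, the terms $e>H$ are negligible.

In the same way we remove the condition $mn\le X$, by splitting $n$ into intervals of length $N/H$. We also fix the classes of $m$ and $z$ modulo $eq$. By Cauchy--Schwarz in $w$ and Proposition \ref{asymp}, it now suffices to prove, for every piece $\beta'$, that
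\begin{equation}\label{goal}
\sum_{z_1,z_2}\beta'_{z_1}\beta'_{z_2}\,\sigma\I\ll NX^{1/2}(\log X)^{-A}.
\end{equation}
We may assume that $\beta'$ is supported in one quadrant and one class modulo $8$.

For odd $p$ put $G_p:=\sum_{j\geq0,\ p^j\mid\Delta}(\frac\kappa{p^j})$. Expanding $\sigma_p=G_p+(\sigma_p-G_p)$ gives
\[
\sigma=\sum_{e\text{ odd}}\mu^2(e)\Phi_e\sum_{\substack{d\mid\Delta\\(d,2e)=1}}\js\kappa d,\qquad\Phi_e:=\sigma_2\prod_{p\mid e}(\sigma_p-G_p).
\]
Here $\Phi_e$ depends only on $\Delta_e:=(\Delta,(2e)^\infty)$ and on $\kappa$ modulo $\Delta_e$. By \eqref{sigma}, the absolute values of the terms have sum $O(\tau(\Delta)^C)$. Apart from $O(N^2H^{-1/2})$ pairs, the squarefull part of $\Delta$ is at most $H$. In that case the terms $e>H^3$ have sum $O(\tau(\Delta)^C/H)$, and the other terms have $\Delta_e\le2H^4$. So we may restrict to $e\le H^3$ and $\Delta_e\le2H^4$ for all pairs. We fix $e$, $\Delta_e$, and the classes of $z_1,z_2$ modulo $2e\Delta_e$.

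Next split $z_1,z_2$ into polar boxes of side $\asymp N^{1/2}/H^2$, and discard the pairs of boxes at an angle less than $1/H$. On each remaining pair of boxes, $\Delta\ne0$ and $\I$ is constant up to $O(X^{1/2}/(NH))$. Thus \eqref{goal} follows once we show, for the resulting pieces $\beta^{(1)},\beta^{(2)}$ and every $A$, that
\begin{equation}\label{goal2}
\sum_{(d,2e)=1}\ \sum_{d\mid\Delta}\beta^{(1)}_{z_1}\beta^{(2)}_{z_2}\js\kappa d\ll N^2(\log X)^{-A}.
\end{equation}

\subsection{Proof of \eqref{goal2}}
Write $z_j=r_j+is_j$, and recall that $z_2\equiv\kappa z_1\,(\Delta)$. For $d\le H_1$, fix $z_1,z_2$ modulo $d$ and apply Lemma \ref{sw}.

For $H_1<d\le N/H_1$, write $d=d_0d_1$ with $d_0:=(d,r_1^\infty)$, and put $D_0:=H_1^{\eta_0/10}$. The number of pairs $(z_1,z_2)$ for which some $d_0>D_0$ occurs is
\[
\ll\sum_{d_0>D_0}\frac{N^2}{d_0\rad(d_0)}\ll N^2D_0^{-1/2},
\]
so these terms are negligible. Otherwise fix $d_0$ and the classes of $z_1,z_2$ modulo $d_0$, in at most $D_0^5$ ways. The condition on $d_1$ becomes $\overline{r_1}s_1\equiv\overline{r_2}s_2\,(d_1)$, and $(\frac\kappa{d_1})=(\frac{r_1}{d_1})(\frac{r_2}{d_1})$. By Cauchy--Schwarz and Lemma \ref{jacobi}, the total is $O(N^2(\log X)^CD_0^5(H_1/D_0)^{-\eta_0})$, which is acceptable.

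For $d>N/H_1$ we use quadratic reciprocity, as in \cite[Section 17]{FI}. Let $n^\circ$ denote the odd part of $|n|$. Put $l:=(r_1,r_2)$, $r_j=lr_j'$ and $\Delta=l\Delta'$. Then $\kappa s_1\equiv s_2\,(l)$, $\kappa r_1'\equiv r_2'\,(\Delta')$, and $0<r_1'r_2'\equiv1\,(8)$. Since $\Delta'=r_1's_2-r_2's_1$,
\[
\js\kappa{\Delta^\circ}=\js{s_1s_2}l\js{\Delta'}{r_1'r_2'}=\js{s_1s_2}l\js{-r_2's_1}{|r_1'|}\js{r_1's_2}{|r_2'|}=\js{s_1}{|r_1|}\js{s_2}{|r_2|}.
\]
Writing $|\Delta|=\Delta_edd'$, we have $d'\le2H_1$ and
\[
\js\kappa d=\js{s_1}{|r_1|}\js{s_2}{|r_2|}\js\kappa{\Delta_e^\circ d'}.
\]
Fix $d'$ and the classes of $z_1,z_2$ modulo $d'$. The only condition still linking $z_1$ and $z_2$ is $|\Delta|>\Delta_ed'N/H_1$. Subdividing into boxes of side $N^{1/2}/H_2$ removes it, apart from $O(N^2/H_2)$ pairs. Lemma \ref{sw} now applies. This proves \eqref{goal2}, and hence Proposition \ref{ap}. \qed

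\section{A pseudorandom majorant}\label{majsection}
\subsection{Construction}
Let $w_0\ge10$ be a constant and $W:=8\prod_{p\le w_0}p$. Call $v\in(-W,0]$ \emph{admissible} if $(v,W)=1$ and $\pi_v:=\PP(\n\equiv v\,(W))>0$. Fix such a $v$, and let $X=WL$ with $L$ a large integer. Put
\[
D:=X^{0.68},\qquad P_0:=\exp(\sqrt{\log X}),\qquad P_1:=D^{1/3}.
\]

Let $\theta_0(n)$ be an upper bound beta sieve for the primes $p<P_0$, of level $X^{0.001}$. Let $\theta_1(n)$ be the upper bound linear sieve of level $D$ for the primes in $[P_0,P_1)$. That is, $\theta_1(n)$ is the sum of $\mu(d)$ over the divisors $d=p_1\cdots p_k$ of $n$ with
\begin{equation}\label{rosser}
P_1>p_1>\dots>p_k\ge P_0,\qquad p_1\cdots p_{i-1}p_i^3<D\quad\text{for all odd }i\le k .
\end{equation}
Both are non-negative, and $\theta:=\theta_0\theta_1$ equals $1$ at the primes $p\ge P_1$. The fundamental lemma and the linear sieve bound with $F(3)=2e^\gamma/3$ (see \cite[Chapters 6 and 12]{odc}) give
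\begin{gather}
\EE\big|\theta_0(\n)-\one_{p\mid\n\Rightarrow p\ge P_0}\big|\ll_A(\log X)^{-A},\label{fl}\\
\EE\,\theta_1(\n)\le\Big(\frac{2e^\gamma}3+o(1)\Big)\prod_{P_0\le p<P_1}(1-\varrho(p)).\nonumber
\end{gather}
By independence and Mertens' theorem, $\Theta:=\EE[\theta(\n)\one_{\n\equiv v\,(W)}]$ satisfies
\[
\frac1{\log X}\ll_W\Theta\le(2+o(1))\frac{\mathfrak S_W\pi_v}{\log D}.
\]

For $1\le m\le L$ and $n=Wm+v$ define
\[
\nu(m):=\frac{4n^{1/4}r(n)\theta(n)}{3c_0W\Theta},\qquad f(m):=\nu(m)\one_{n\ge P_1\text{ is prime}},
\]
and extend both by zero. We write $\widehat f(\alpha):=L^{-1}\sum_mf(m)e(\alpha m)$. Proposition \ref{ap}, property (H) and partial summation show that
\begin{equation}\label{mean}
\sum_{m\in\mathcal P}f(m)\ge0.34|\mathcal P|-o(L)
\end{equation}
for every arithmetic progression $\mathcal P\subseteq[1,L]$ with difference at most $w_0$.

\subsection{Fourier coefficients}
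\begin{prop}\label{majorant}
There is an absolute $\eta_2>0$ such that, for $L$ large in terms of $w_0$:
\begin{enumerate}
\item[(i)] $|\widehat\nu(\alpha)-\widehat{\one_{[1,L]}}(\alpha)|\le10/w_0$ for all $\alpha$;
\item[(ii)] $\widehat\nu(\alpha)\ll Q^{-4/5}$ for $1\le Q\le X^{\eta_2}$ and $\alpha\notin\M(Q,L)$, with an absolute implied constant.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\eta$ be a small absolute constant.

\emph{Minor arcs.} Suppose that $\alpha\notin\M(X^\eta,L)$. We show that $\widehat\nu(\alpha)\ll X^{-\eta'}$, which gives both claims. None of the numbers $\alpha'=(\alpha+l)/W$, $l\in\ZZ$, lies in $\M(X^\eta,X)$. By partial summation it suffices to show that
\[
\sum_{n\le x}r(n)\theta(n)e(\alpha'n)\ll X^{3/4-\eta'}\qquad(x\le X).
\]
Open both sieves. The terms of \eqref{rosser} with $p_2\cdots p_k\le X^{0.26}$ have total modulus at most $X^{0.261}P_1\le X^{0.49}$, so Proposition \ref{typeiminor} applies.

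For the other terms, let $j$ be least with $n':=p_2\cdots p_j>X^{0.26}$. Then $j\ge3$, so $p_j^5<D$ and $n'\le X^{0.396}$. Fix $j$, and collect all other factors of $n$ into $m'$. The conditions linking the two groups of variables are:
\begin{itemize}
\item $m'n'\le x$, $p_1>p_2$, and $p_{j+1}<p_j$ if $k>j$;
\item the inequalities \eqref{rosser} for odd $i\le j$, which combine into one upper bound for $p_1$ in terms of $n'$;
\item those for odd $i>j$, which combine into one upper bound for $n'$ in terms of $p_1,p_{j+1},\dots,p_k$.
\end{itemize}
Each compares an integer of size $X^{O(1)}$ depending on one group with such an integer depending on the other. Fourier expansion removes each at the cost of a factor $O(\log X)$. Proposition \ref{typeii} then gives the required bound.

\emph{Major arcs.} Let $\alpha=t/q+\xi$ with $(t,q)=1$, $q\le X^\eta$ and $|\xi|\le X^\eta/L$. Proposition \ref{typei} and partial summation give
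\begin{gather*}
\widehat\nu(\alpha)=G\int_0^1e(\xi Ly)\,dy+O(X^{-\eta'}),\\
G:=\frac1\Theta\,\EE\Big[\theta(\n)\one_{\n\equiv v\,(W)}e\Big(\frac{t(\n-v)}{Wq}\Big)\Big].
\end{gather*}
If $q=1$ then $G=1$. By (H), $G=0$ unless $q$ is squarefree and coprime to $W$. For odd $p\nmid t'$, the bounds for quadratic and quartic Gauss sums give
\[
|\EE\,e(t'\n/p)|\le\frac{3p+1}{p^2-1}\le\frac4p,\qquad\big|\EE[e(t'\n/p)\mid p\nmid\n]\big|\le\frac9p .
\]
If $q\le(\log X)^{20}$, then \eqref{fl} yields $|G|\le\prod_{p\mid q}(9/p)+(\log X)^{-20}$. For larger $q$, opening the sieves gives $G\ll_Wq^{-1+\eps}(\log X)^2$, so that $|G|\le q^{-4/5}$.

In all cases $G\ll q^{-4/5}$ with an absolute constant, and $|G|\le9/w_0+o(1)$ if $q>1$. This proves (i). It also proves (ii), since the integral is $O((1+L|\xi|)^{-1})$ and $\alpha\notin\M(Q,L)$ implies $q(1+L|\xi|)>Q$.
\end{proof}

\subsection{Large values}
The following argument is due to Bourgain \cite{bou}.
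\begin{lemma}\label{bourgain}
Let $X^{-\eta_2/3}\le\delta\le2$. If $\alpha_1,\dots,\alpha_R$ are $1/L$-separated modulo $1$ and $|\widehat f(\alpha_r)|\ge\delta$, then $R\ll\delta^{-8/3}$, with an absolute implied constant.
\end{lemma}
\begin{proof}
Since $0\le f\le\nu$, Cauchy--Schwarz gives $\delta^2R^2\ll\sum_{r,s}|\widehat\nu(\alpha_r-\alpha_s)|$. Put $Q_0:=C\delta^{-5/2}$ and $E(n):=\sum_re(n\alpha_r)$, and let $\tau_0(n)$ count the divisors of $n$ up to $Q_0$. For $Q\le Q_0$, the Fej\'er kernel shows that the number of pairs with $\alpha_r-\alpha_s\in\M(Q,L)$ is
\begin{align*}
\ll\frac QL\sum_{q\le Q}\sum_{|k|\le L/Q}|E(qk)|^2&\ll\frac{Q^2R^2}L+\frac QL\sum_{n\le L}\tau_0(n)|E(n)|^2\\
&\ll QQ_0^{1/20}R+R^2/Q_0.
\end{align*}
Here we used the large sieve when $\tau_0(n)\le Q_0^{1/20}$. For the other $n$ we used $|E(n)|\le R$ and $\sum_{n\le L}\tau_0(n)^{100}\ll L(\log 2Q_0)^{O(1)}$. Summing over dyadic $Q$ with Proposition \ref{majorant}(ii) gives $\delta^2R^2\ll Q_0^{1/4}R+Q_0^{-4/5}R^2$. For large $C$ this implies $R\ll\delta^{-21/8}$.
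\end{proof}

\section{Proof of Theorem \ref{main}}\label{finalsection}
We choose a small absolute constant $\delta_1>0$, then $w_0$ large in terms of $\delta_1$, and let $L\to\infty$. Implied constants are absolute unless indicated.

Every $N\equiv3\,(4)$ is congruent modulo $W$ to a sum $v_1+v_2+v_3$ of admissible residues. Indeed, modulo $16$ the form $a^2+b^4$ takes the values $1,5,9$. Modulo an odd prime $p$ it takes every non-zero square value and some non-square value $a^2+1$. This gives more than $p/2$ reduced classes, so already two summands cover every class.

Fix admissible $v_1,v_2,v_3$, and let $f_1,f_2,f_3$ be the corresponding functions from Section \ref{majsection}. If $f_1*f_2*f_3(m)>0$, then $Wm+v_1+v_2+v_3$ is a sum of three primes of the form $a^2+b^4$. We claim that this convolution vanishes for fewer than
\[
Z:=\lfloor X^{3/(2\log\log X)}\rfloor
\]
integers $m\in[L/2,L]$. Summing over the classes modulo $W$ and over dyadic $L$ then gives the theorem. Suppose instead that it vanishes on a set $\Z\subseteq[L/2,L]$ of size $Z$, and put $K(\alpha):=\EE_{m\in\Z}e(\alpha m)$.

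Let $f$ be one of the $f_i$. We have $|\widehat f(\alpha)|=C_W(\log X)|F(\alpha/W)|$ for some $F$ as in Theorem \ref{moment} and a constant $C_W\geq1$. That theorem, applied with the set $W\Z$, gives
\[
L\int_{|\widehat f|\le X^{-\eta_2/3}}|\widehat f|^3|K|\ll_W\LL(\log X)^5\big(X^{-\eta_2/12}+Z^{-1/2}\big)=o(1),
\]
because $\LL=X^{(\log2+o(1))/\log\log X}$ and $\log2<3/4$. Lemma \ref{bourgain} covers the larger values of $|\widehat f|$, which are at most $2$. Hence
\begin{equation}\label{restriction}
L\int_0^1|\widehat f|^3|K|\ll1,\qquad L\int_0^1\min(\delta_1,|\widehat f|)^3|K|\ll\delta_1^{1/3}.
\end{equation}

We now construct a bounded model for $f$. Let $\{\alpha_r\}$ be a maximal $1/L$-separated subset of $\{|\widehat f|\ge\delta_1\}$. It has $O(\delta_1^{-8/3})$ elements. By the pigeonhole principle,
\[
\mathcal H:=\{0\le h\le\delta_1L:\ \|h\alpha_r\|\le\delta_1\text{ for all }r\}
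\]
has $|\mathcal H|\gg_{\delta_1}L$, uniformly in $w_0$. Put $g(m):=\EE_{h,h'\in\mathcal H}f(m-h-h')$. Then
\begin{equation}\label{model}
|\widehat g|\le|\widehat f|,\qquad|\widehat f-\widehat g|\ll\min(\delta_1,|\widehat f|).
\end{equation}
By $f\le\nu$, Proposition \ref{majorant}(i) and Parseval's identity,
\[
0\le g\le1+\frac{10L}{w_0|\mathcal H|}\le1+\delta_1 .
\]
A progression $\mathcal P\subseteq[1,L]$ with $|\mathcal P|\ge\eta_1L$ has difference at most $w_0$. So \eqref{mean} gives $\sum_{m\in\mathcal P}g(m)\ge0.34|\mathcal P|-\delta_1L$. If $\delta_1$ is small enough, $g\one_{[1,L]}/(1+\delta_1)$ satisfies the hypothesis of Lemma \ref{dense}.

Let $g_1,g_2,g_3$ be the models of $f_1,f_2,f_3$. By Lemma \ref{dense} and the definition of $\Z$,
\begin{align*}
c_1L^2&\le\EE_{m\in\Z}\big(g_1*g_2*g_3-f_1*f_2*f_3\big)(m)\\
&=L^3\int_0^1\big(\widehat g_1\widehat g_2\widehat g_3-\widehat f_1\widehat f_2\widehat f_3\big)\overline K\,d\alpha .
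\end{align*}
By \eqref{restriction}, \eqref{model} and H\"older's inequality for the measure $|K|\,d\alpha$, the right-hand side is $O(\delta_1^{1/9}L^2)$. This is a contradiction if $\delta_1$ is small enough. \qed

\end{document}
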